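\documentclass[preprint]{elsarticle}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\CSP}{\textsc{Continuous Skolem Problem}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{open}[thm]{Open Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\PR}{\mathbb{R}_{\geq 0}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OK}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\begin{frontmatter}

\title{The Continuous Skolem-Pisot Problem is NEXP-Hard: On the Intractability
of Reachability for Linear Ordinary Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complexity of deciding whether a solution of a linear differential
equation with constant coefficients has a zero, or stays nonnegative, on the
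half-line. Bell, Delvenne, Jungers and Blondel showed that detecting a negative
value is NP-hard, and asked about the hardness of detecting a zero. We show that
both tasks are hard for nondeterministic exponential time, even when all the data
are integers. It follows, without any unproved assumption, that neither problem
lies in P, NP or coNP. The proof uses units of number fields to make a single time
variable carry many integer unknowns of doubly exponential size.
\end{abstract}

\end{frontmatter}

\section{Introduction}\label{intro}

The Skolem-Pisot problem is to decide whether some term of a given linear recurrent
sequence vanishes. Algorithms are known for recurrences of depth at most four
\cite{MST84,V85}, and the general case is open; see \cite{LOW26} for a recent
account. V.~Blondel and N.~Portier proved that the problem is NP-hard \cite{BP02}.

In this paper we shall be concerned with the version in continuous time, introduced
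by P.~Bell, J.-C.~Delvenne, R.~Jungers and V.~Blondel in \cite{BDJB}. An instance
consists of a square matrix $A$ and vectors $c$, $x(0)$ with real algebraic entries.
It defines a trajectory by $\frac{dx(t)}{dt}=Ax(t)$, and hence a function
$$
f(t)=c^T\exp(At)x(0).
$$
The \CSP{} asks whether $f(t)=0$ for some $t\in\PR$. The \emph{nonnegativity
problem} asks whether $f(t)\geq 0$ for all $t\in\PR$. Besides settling several
decidable cases, the authors of \cite{BDJB} proved that it is NP-hard to detect a
negative value, so that the nonnegativity problem is coNP-hard under many-one
reductions. They asked whether the \CSP{} is NP-hard as well.

The decidable cases were considerably extended by V.~Chonev, J.~Ouaknine and
J.~Worrell. Assuming Schanuel's conjecture, the existence of a zero is decidable on
a bounded interval \cite{COW16}, and on the half-line for equations of order at
most eight \cite{COW23}. The same authors showed that a general algorithm would
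allow one to compute the Diophantine approximation type of every real algebraic
number \cite{COW16}. This explains why an algorithm is hard to find, but it gives
no lower bound on the running time of one.

The reduction of \cite{BDJB} uses Kronecker's theorem to let a trajectory fill a
torus, and so encodes the minimisation of a polynomial over a compact set. By a
similar mechanism, J.~Ouaknine and J.~Worrell showed that the discrete
nonnegativity problem is hard for the universal theory of the reals \cite{OW14}.
That theory lies in PSPACE \cite{Ca88}, and by a recent preprint even in the
counting hierarchy \cite{Me26}. We know of no stronger complexity lower bound for
these problems in either setting. In particular, the known bounds do not exclude a
polynomial time algorithm unless one assumes an unproved separation of complexity
classes.

We shall raise the lower bound of \cite{BDJB} from NP to NEXP, the class of
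languages accepted in nondeterministic time $2^{\mathrm{poly}(n)}$.

\begin{thm}\label{mainThm}
Let $\mathcal L\in\mathrm{NEXP}$. From a word $w$ one can compute, in polynomial
time, an integer matrix $A$ and integer vectors $c,x(0)$ such that
$f(t)=c^T\exp(At)x(0)$ satisfies $f(0)>0$ and:
\begin{itemize}
\item if $w\in\mathcal L$, then $f(t)<0$ for some $t>0$;
\item if $w\notin\mathcal L$, then $f(t)>0$ for all $t\geq0$.
\end{itemize}
Hence the \CSP{} is NEXP-hard and the nonnegativity problem is coNEXP-hard. If
$x(0)$ is allowed real algebraic entries, then $A$ may moreover be taken to have
all its eigenvalues on the imaginary axis.
\end{thm}

Matrices are written out in full and integers are written in binary, so no succinct
encoding of the input is involved. As a consequence, neither problem is in NP or
in coNP. The theorem does not settle whether they are decidable.

Let us indicate what the proof takes from earlier work. Encoding a Diophantine
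equation by a sum of squares involving sines goes back to D.~Richardson
\cite{Ri68}. He passes to one variable by using sines of nonlinear arguments, which
a linear system cannot produce. The observation that a factor $t$ in front of a
trigonometric term lets $f$ detect good Diophantine approximations underlies the
hardness results of \cite{COW16,COW23}. We apply it to the classical approximations
furnished by Pisot numbers \cite{Ca57}. The NEXP-hard Diophantine problem of
Section~\ref{diophSec} combines ideas of K.~Manders and L.~Adleman \cite{MA78} and
of A.~Bertoni, G.~Mauri and N.~Sabadini \cite{BMS85}, and we claim no novelty for
it. Our contribution is the construction of Section~\ref{encSec}, by which a linear
system of polynomial dimension searches for integer solutions having exponentially
many digits. Theorem~\ref{mainThm} is deduced in Section~\ref{hardSec}.

\section{Preliminaries}\label{prelimSec}

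We denote by $\|x\|$ the distance from $x\in\R$ to the nearest integer. For a
statement $P$, the symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise. Logarithms
are natural. Elements of a number field are given by their coordinates in a basis
over $\Q$. We refer to \cite{Pa94} for complexity theory.

Let $L\subseteq\R$ be a number field. An \emph{oscillatory polynomial} over $L$ is a
function of the form
$$
h(t)=\sum_j\bigl(P_{1,j}(t)\cos(\lambda_jt)+P_{2,j}(t)\sin(\lambda_jt)\bigr),
\qquad \lambda_j\in L,\quad P_{i,j}\in L[X],
$$
given by the list of all its frequencies $\lambda_j$ and all its coefficients. A sum
of oscillatory polynomials, or a product of two, can be put in this form in
polynomial time. So can a polynomial of polynomially bounded degree in $t$ and a
\emph{bounded} number of functions $\sin(\lambda t)$. The last restriction is
essential, since a product of many sines may have exponentially many frequencies.

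We shall need three known results. The first is the form of the PSPACE-completeness
of quantified Boolean formulas that the proof in \cite{SM73} yields when $k$ bits of
the input are left as variables.

\begin{thm}\label{SMThm} (\textsc{Stockmeyer-Meyer})
Let $\mathcal R$ be a set of pairs of words that is decidable in polynomial space.
Given $w$, and $k$ in unary, one can compute in polynomial time a prenex quantified
Boolean formula with $k$ free variables that holds at $i\in\{0,1\}^k$ if and only if
$(w,i)\in\mathcal R$.
\end{thm}

\begin{thm}\label{divThm} (\textsc{Chiu-Davida-Litow}, see \cite{HAB02})
The sum and the product of a list of natural numbers, and the integer quotient of
two natural numbers, all written in binary, are computable in logarithmic space.
\end{thm}

\begin{thm}\label{RamThm} (\textsc{Ramachandra}, see \cite[Theorem 8.3]{Wa97})
Let $\zeta$ be a primitive $q$-th root of unity, where $q>4$ and
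$q\not\equiv2\pmod 4$. The units $(1-\zeta^{ij})/(1-\zeta^{i})$, with $0<i,j<q$ and
$\gcd(j,q)=1$, generate a subgroup of finite index in the unit group of
$\Z[\zeta]$.
\end{thm}

We shall also use a quantitative form of Kronecker's theorem, obtained by the usual
positive kernel argument.

\begin{lem}\label{KronLem}
Let $0<\eta\leq\min(1/10,M^{-2})$, $H=\lceil\eta^{-3}\rceil$ and $\lambda>0$.
Suppose that $\vartheta\in\R^M$ satisfies $\|h\cdot\vartheta\|\geq\lambda$ for all
nonzero $h\in\Z^M\cap[-H,H]^M$. Then for every $\chi\in\R^M$, any set $I$ of at least
$(2H+1)^M/\lambda$ consecutive integers contains a $b$ such that
$\|b\vartheta_j-\chi_j\|\leq\eta$ for $1\leq j\leq M$.
\end{lem}

\begin{proof}
The function $k(x)=\prod_j\cos^{2H}(\pi x_j)$ has nonnegative Fourier coefficients,
supported in $[-H,H]^M$ and summing to $1$. The constant coefficient is the largest,
so it is at least $(2H+1)^{-M}$. Summing geometric series, we see that the mean of
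$k(b\vartheta-\chi)$ over $b\in I$ is at least
$$
(2H+1)^{-M}-\frac1{2\lambda|I|}\ \geq\ \frac12(2H+1)^{-M}\ \geq\ \eta^{4M}\ \geq\ e^{-4/\eta}.
$$
On the other hand, if $\|x_j\|>\eta$ for some $j$, then
$k(x)\leq e^{-\pi^2\eta^2H}\leq e^{-\pi^2/\eta}$. This cannot happen at
$x=b\vartheta-\chi$ for every $b\in I$.
\end{proof}

\section{Diophantine Equations with Large Solutions}\label{diophSec}

We first establish the hardness of the problem from which we shall reduce. A
\emph{straight-line program} starts from the constant $1$. At each step it forms the
sum, difference or product of two earlier values, or the quotient or remainder of an
earlier value by a positive earlier value. The following lemma is in essence due to
\cite{BMS85}.

\begin{lem}\label{slpLem}
Let $C(w)\in\N$ have at most $2^k$ binary digits, where $k\geq1$ is a polynomial in
$|w|$. Suppose that its $i$-th digit is computable from $(w,i)$ in polynomial space.
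Then a straight-line program for $C(w)$ can be constructed from $w$ in polynomial
time.
\end{lem}

\begin{proof}
By Theorem~\ref{SMThm}, the $i$-th digit is the truth value of a prenex formula
$\Phi$ whose free variables $z_0,\ldots,z_{k-1}$ are the bits of $i$. Let
$z_k,\ldots,z_{v-1}$ be its bound variables, with $z_{v-1}$ innermost, and put
$H=2^v$. The \emph{table} of a Boolean function $\phi$ of $z_0,\ldots,z_{l-1}$ is the
polynomial $\sum_{i<2^l}\phi(i)X^i$. We must evaluate the table of $\Phi$ at $2$.

Let $X_r=2^{H^{4r}}$ for $r\geq1$. Repeated squaring computes $X_r$ in $O(rv)$ steps.
If $P$ is a table and $2\leq Y\leq X_r^{H^2}$, then $0\leq P(Y)<Y^H<X_{r+1}-Y$, and so
\begin{equation}\label{baseEq}
P(Y)=P(X_{r+1})\bmod(X_{r+1}-Y).
\end{equation}

The table of the constant true is $\prod_{j<l}(1+X^{2^j})$. That of $z_j$ is obtained
by replacing the $j$-th factor by $X^{2^j}$. Negation is subtraction from the table
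of true. The tables for $z_{l-1}=0$ and $z_{l-1}=1$ are the remainder and the quotient
by $X^{2^{l-1}}$. All this can be carried out on values at any $X=X_r$.

For conjunction, let $P=\sum p_iX^i$ and $P'=\sum p'_jX^j$ be tables. We have
$$
P(X^{H+1})P'(X^{H^2-H})\equiv\sum_{0\leq i,j<H}p_ip'_jX^{\,i+H((i-j)\bmod H)}
\pmod{X^{H^2}-1}.
$$
The exponents on the right are distinct and smaller than $H^2$. At $X=X_r$ the right
side is therefore the remainder of the left side. Reducing it modulo $X^H$ leaves
$\sum_ip_ip'_iX^i$. By (\ref{baseEq}), we can thus compute the table of a conjunction
at $X_r$ from the two tables at $X_{r+1}$.

The table of $\Phi$ results from a polynomial number $s$ of these operations, a
quantifier being a conjunction or disjunction of two restrictions. We start at
$X_{s+2}$ and move all tables down one level at each operation, using
(\ref{baseEq}). A last use of (\ref{baseEq}), with $Y=2$, gives $C(w)$.
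\end{proof}

A \emph{quadratic system} is a finite system of polynomial equations of degree at
most two with integer coefficients. The proof below follows \cite{MA78} in using the
solutions of a quadratic congruence to guess a string of bits.

\begin{thm}\label{diophThm}
Let $\mathcal L\in\mathrm{NEXP}$. From a word $w$ one can compute in polynomial time a
quadratic system $\mathcal S$ and a number $n$ in unary with the following
properties. If $w\in\mathcal L$, then $\mathcal S$ has an integer solution whose
entries are at most $2^{2^n}$ in absolute value. If $w\notin\mathcal L$, then
$\mathcal S$ has no integer solution.
\end{thm}

\begin{proof}
Padding the words of $\mathcal L$ to a suitable exponential length gives a language
in NP. It reduces to \textsc{Subset Sum} in logarithmic space \cite{Pa94}. We obtain
$a_1,\ldots,a_\ell,s\in\N$ such that $w\in\mathcal L$ if and only if
$\sum_ib_ia_i=s$ for some $b\in\{0,1\}^\ell$.

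Put $B=1+s+\sum_ia_i$. Let $e$ be the number of binary digits of $2\ell B$, and let
$m_i$ be the $e$-th power of the $i$-th prime, so that $m_i>2\ell B$. Define
$$
P=\prod_{i=1}^\ell m_i,\qquad
W=\sum_{i=1}^\ell\left\lfloor\frac{m_ia_i}{B}\right\rfloor\frac{P}{m_i}.
$$
An integer $x$ satisfies $P\mid x(x-1)$ if and only if $x\equiv b_i\pmod{m_i}$ for
some $b\in\{0,1\}^\ell$ and all $i$. Every $b$ arises from some $x\in[0,P)$. For such
$x$ and $b$,
$$
\frac{xW}{P}-\frac sB\equiv\frac{\sum_ib_ia_i-s}{B}-\rho\pmod 1,
\qquad\text{where } 0\leq\rho<\frac1{2B}.
$$
Since $|\sum_ib_ia_i-s|<B$, the left side is within $1/(2B)$ of an integer exactly
when $\sum_ib_ia_i=s$. Thus $w\in\mathcal L$ if and only if there are integers $x,y,z$
with
\begin{equation}\label{MAEq}
x(x-1)=Pz,\qquad -P\leq 2B(xW-yP)-2sP\leq P.
\end{equation}
In that case we may take $0\leq x,z<P$ and $|y|\leq W+2$.

By Theorem~\ref{divThm}, the numbers $B,s,P,W$ are computable in logarithmic space
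from the padded word. Their digits are therefore computable in space polynomial in
$|w|$, and Lemma~\ref{slpLem} provides straight-line programs for them. Introduce an
unknown for each step of these programs and for each subexpression of (\ref{MAEq}).
Express a division of $a$ by $a'$ as $a=qa'+r$ with $0\leq r\leq a'-1$, and express
each inequality by a sum of four squares. This gives $\mathcal S$. A program with $j$
steps produces only values of absolute value at most $2^{2^j}$, so the required bound
holds with $n$ polynomial in $|w|$.
\end{proof}

\section{Diophantine Equations in Continuous Time}\label{encSec}

Throughout this section $n$ is an even integer exceeding a sufficiently large
absolute constant, and $\mathcal S$ is a quadratic system of description length at
most $n$. ``Polynomial'' bounds are polynomial in $n$. We shall build a list of
oscillatory polynomials, called \emph{tests}, which are simultaneously small only at
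times that encode a solution of $\mathcal S$.

The plan is as follows. Some tests force $t/\pi$ to be close to an integer $y$ of a
number field $K$, all of whose other conjugates are small. These conjugates can then
be read from the phases of the system. Dividing $y$ by a fixed unit $u$ of doubly
exponential size gives another integer $z$ of $K$. The unknowns of $\mathcal S$ will
be the coordinates of a $2\times2$ determinant formed from $z$.

The unit $u$ is too large to be written in the instance. It is guessed, to low
precision, by further phases, and checked by repeated squaring. The determinant makes
this workable in two ways. Its conjugates are differences of just two products, so
the errors in the guesses can be corrected additively, through logarithms. Also, its
level sets contain many lines, along which we can move $z$ until all the guesses are
right.

\subsection{The Number Field}

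Choose a prime $p$ with $2n+3\leq p\leq4n+6$, and put
$$
m=\frac{p-1}2,\qquad d=4m,\qquad \theta=2\cos\frac{2\pi}p,\qquad
\varphi=\frac{1+\sqrt5}2 .
$$
The fields $F=\Q(\theta)$ and $K=F(\sqrt2,\sqrt5)$ are totally real and Galois over
$\Q$, of degrees $m$ and $d$. In this section $\tau$ ranges over the automorphisms
of $F$, and $\sigma$ over those of $K$. The discriminants of $F$, $\Q(\sqrt2)$ and
$\Q(\sqrt5)$ are pairwise coprime. The ring of integers $\OK$ of $K$ therefore has
the basis $e_0,\ldots,e_{d-1}$ given by
$$
(e_{4j},e_{4j+1},e_{4j+2},e_{4j+3})=\theta^j\,(\varphi,\ \sqrt2\varphi,\ 1,\ \sqrt2),
\qquad 0\leq j<m.
$$
Let $\omega_0,\ldots,\omega_{d-1}$ be the dual basis for the trace $\Tr$ of $K$ over
$\Q$. Then
\begin{equation}\label{dualEq}
\sum_l\sigma(e_l)\,\omega_l=\sum_le_l\,\sigma(\omega_l)=[\sigma=\id].
\end{equation}
Similarly, let $\theta_0^*,\ldots,\theta_{m-1}^*$ be the basis of $F$ dual to
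$1,\theta,\ldots,\theta^{m-1}$.

Each $z\in\OK$ can be written uniquely as $z_0+z_1\sqrt2+z_2\varphi+z_3\sqrt2\varphi$
with $z_i\in\Z[\theta]$. We define $\det z=z_0z_3-z_1z_2\in\Z[\theta]$. Let
$\tau_{\pm\pm}$ be the four extensions of $\tau$ to $K$, where the two signs are those
given to $\sqrt2$ and $\sqrt5$. Define multiplicative maps
$$
N_{\tau,+}(z)=\tau_{++}(z)\,\tau_{--}(z),\qquad
N_{\tau,-}(z)=\tau_{+-}(z)\,\tau_{-+}(z).
$$
Taking determinants in
$$
\begin{pmatrix}\tau_{++}(z)&\tau_{+-}(z)\\ \tau_{-+}(z)&\tau_{--}(z)\end{pmatrix}
=\begin{pmatrix}1&\sqrt2\\1&-\sqrt2\end{pmatrix}
\begin{pmatrix}\tau(z_0)&\tau(z_2)\\ \tau(z_1)&\tau(z_3)\end{pmatrix}
\begin{pmatrix}1&1\\ \varphi&1-\varphi\end{pmatrix}
$$
gives the identity
\begin{equation}\label{detEq}
N_{\tau,+}(z)-N_{\tau,-}(z)=2\sqrt{10}\;\tau(\det z).
\end{equation}

We shall need $M=m(2n+4)+1$ further frequencies. Choose a prime $p'$ with
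$2M+3\leq p'\leq4M+6$, and put $\gamma=2\cos(2\pi/p')$ and $L=K(\gamma)$. The field
$L$ is again totally real and Galois over $\Q$. As $p'$ does not divide $40p$, the
degree of $\gamma$ over $K$ is $(p'-1)/2$. Hence $1,\gamma,\ldots,\gamma^M$ are
linearly independent over $K$. We set
$$
D=[L:\Q],\qquad \delta=\frac1{20D},\qquad E=2000DMd^2+1,\qquad \kappa=\frac1E .
$$
Thus $E$ is odd and polynomially bounded, and $\kappa\leq\delta/(100Md^2)$.

\begin{lem}\label{unitLem}
One can compute in polynomial time a totally positive unit $\varepsilon\in\OK$ such
that $\log\varepsilon$ is polynomially bounded, $\log\varepsilon\geq8E$, and
$$
\left|\log\sigma(\varepsilon)+\frac{\log\varepsilon}{d-1}\right|\leq\delta\log\varepsilon
\qquad\text{for all }\sigma\neq\id.
$$
\end{lem}

\begin{proof}
Let $q=40p$. The field $K$ is a subfield of index $8$ of the $q$-th cyclotomic field.
Take the norms to $K$ of the units in Theorem~\ref{RamThm}. These norms $\upsilon$ are
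totally positive and generate a subgroup of finite index in $\OK^\times$. By
Dirichlet's unit theorem, their vectors $(\log\sigma(\upsilon))_\sigma$ span the
hyperplane of $\R^d$ on which the coordinates sum to zero. Each unit in
Theorem~\ref{RamThm} is a sum of fewer than $q$ roots of unity, and so is its inverse.
The entries of our vectors are therefore at most $8\log q$ in absolute value.

A totally positive unit $\upsilon\neq1$ has a conjugate that is at least $2$, because
the norm of $\upsilon-1$ is a nonzero integer. So the nonzero points of the lattice
generated by our vectors have length at least $\log2$. By Minkowski's theorem, the
Gram determinant of any subfamily is either $0$ or at least $(\log^22/d)^d$.
Consequently polynomially many digits of precision suffice to select a basis
$\upsilon_1,\ldots,\upsilon_{d-1}$ greedily, and to solve linear systems in it.

Let $C=8d\log q$, and let $\Lambda$ be a polynomially bounded integer exceeding
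$C+2C/\delta+8E$. Consider the vector whose entry is $(d-1)\Lambda$ at $\id$ and
$-\Lambda$ elsewhere. Compute integers $k_j$ within $1$ of its coordinates in the
selected basis, and let $\varepsilon=\prod_j\upsilon_j^{k_j}$. Then
$|\log\varepsilon-(d-1)\Lambda|\leq C$, and $|\log\sigma(\varepsilon)+\Lambda|\leq C$ for
$\sigma\neq\id$. The stated inequalities follow. Finally, the $k_j$ have polynomially
many digits, so the conjugates
$\sigma(\varepsilon)=\exp(\sum_jk_j\log\sigma(\upsilon_j))$ can be approximated in
polynomial time. The integer coordinates $\Tr(\omega_l\varepsilon)$ are then found by
rounding.
\end{proof}

We put $u=\varepsilon^{2^n}$ and $Z=u^{1/(d-1)}$. These two numbers occur only in the
analysis and are never computed. They satisfy
\begin{equation}\label{uEq}
u^\kappa\geq2^{8\cdot2^n},\qquad u^{20\delta}\leq Z\leq u^{1/11},\qquad
u^{-\delta}\leq Z\sigma(u)\leq u^{\delta}\quad(\sigma\neq\id).
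\end{equation}

\medskip\noindent\textbf{Convention on constants.}
We call a quantity \emph{moderate} if its absolute value is at most $2^{n^C}$ for an
absolute constant $C$. Examples are $2^n$, the discriminant $\Delta$ of $K$, and all
conjugates of $e_l$, $\omega_l$, $\theta_j^*$, $\varepsilon^{\pm1}$ and
$\gamma,\ldots,\gamma^M$. Sums and products of polynomially many such quantities are
moderate. \emph{In the rest of this section, the constants implied by $O(\cdot)$ and
$\ll$ are moderate.}

We shall use a threshold $T_0=2^{n^{C_0}}$, on which no implied constant depends. The
absolute integer $C_0$ is chosen last. We take it so large that for $t\geq T_0$ the
implied constants in our finitely many estimates are at most $t^{\kappa/4}/100$. This
is possible because $1/\kappa$ is polynomially bounded. By (\ref{uEq}), and since $n$
is large, each moderate quantity that we meet, $T_0$ included, is at most
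$u^{\kappa/100}$.

\subsection{Reading an Algebraic Integer from the Time}

We call $t$ a \emph{lattice time} if $t\geq T_0$ and $|\sin(\omega_lt)|\leq t^{-\kappa}$
for all $l$. We may then write $\omega_lt=\pi k_l+\psi_l$, with $k_l\in\Z$ and
$|\psi_l|\leq2t^{-\kappa}$. Define
$$
y(t)=\sum_lk_le_l\in\OK,\qquad
\Psi_i(X)=\sum_{j=0}^{m-1}\psi_{4j+i}X^j\quad(0\leq i\leq3).
$$
By (\ref{dualEq}),
\begin{equation}\label{conjEq}
\pi\,\sigma(y(t))=[\sigma=\id]\,t-\sum_{i=0}^3\sigma(e_i)\,\Psi_i(\sigma(\theta)).
\end{equation}
The right side involves all $d$ phases, so a direct expansion of its high powers
would have exponentially many terms. The next lemma avoids this by interpolation.

\begin{lem}\label{sharpLem}
Let $\tau$ be an automorphism of $F$, let $\lambda_1,\lambda_2\in L$, and let $G$ be a
polynomial over $L$ in seven variables. Suppose that the degree of $G$ and the
bit size of these data are polynomially bounded. One can compute in polynomial time
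an oscillatory polynomial $G^\sharp$ over $L$ such that, at every lattice time,
$$
G\bigl(t,\sin(\lambda_1t),\sin(\lambda_2t),\Psi_0(\tau(\theta)),\ldots,\Psi_3(\tau(\theta))\bigr)
=G^\sharp(t)+O(t^{-5}).
$$
\end{lem}

\begin{proof}
Let $J$ be the total degree of $G$. If $\tau(\theta)$ is replaced by a variable $X$,
the left side becomes a polynomial in $X$ of degree at most $Jm$. By Lagrange
interpolation, the left side equals
$$
\sum_{r=0}^{Jm}c_r\,G\bigl(t,\sin(\lambda_1t),\sin(\lambda_2t),\Psi_0(r),\ldots,\Psi_3(r)\bigr),
\qquad c_r=\prod_{r'\neq r}\frac{\tau(\theta)-r'}{r-r'} .
$$
The weights $c_r\in F$ are moderate and do not depend on $t$.

Put $\Omega_{i,r}=\sum_j\omega_{4j+i}r^j\in K$. Since $r$ is an integer, we have
$\Psi_i(r)\equiv\Omega_{i,r}t\pmod\pi$. Moreover $\Psi_i(r)\ll t^{-\kappa}$, so
$|2\Psi_i(r)|\leq t^{-\kappa/2}\leq1/2$. Therefore
$$
\Psi_i(r)=\tfrac12\arcsin\bigl(\sin(2\Omega_{i,r}t)\bigr).
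$$
Define $G^\sharp$ by substituting this in the sum above, with $\arcsin$ replaced by its
Taylor polynomial of degree $2E(J+5)$. The Taylor coefficients of $\arcsin$ lie in
$[0,1]$, so each $\Psi_i(r)$ changes by at most $t^{-J-5}$. The partial derivatives of
$G$ are $O(t^J)$ when its last six arguments lie in $[-1,1]$. The total error is thus
$O(t^{-5})$. Each of the $Jm+1$ summands of $G^\sharp$ is a polynomial of polynomially
bounded degree in $t$ and six sines, and can be expanded in polynomial time.
\end{proof}

\subsection{The Tests}

Let $g(t)=\sin(2\gamma^Mt)$. The $M-1$ functions
$$
t^3\sin^E(2\gamma^jt),\qquad 1\leq j<M,
$$
will be called \emph{registers}. We name them, in any order, $U_\tau$, $V_\tau$ and
$R_{\tau,\nu,i}$, where $\nu\in\{+,-\}$ and $0\leq i\leq n$. Put
$\alpha_{\tau,\nu}=N_{\tau,\nu}(\varepsilon)^{-1}>0$, and consider the products
\begin{equation}\label{muEq}
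\mu_\tau=U_\tau V_\tau,\qquad
\mu_{\tau,\nu,0}=\frac{R_{\tau,\nu,0}}{\alpha_{\tau,\nu}},\qquad
\mu_{\tau,\nu,i}=R_{\tau,\nu,i}R_{\tau,\nu,i-1}^2\quad(1\leq i\leq n).
\end{equation}
At lattice times we also define
$$
\tilde\mu_{\tau,\nu}=\pi^2N_{\tau,\nu}(y(t))\,U_\tau R_{\tau,\nu,n}.
$$
By (\ref{conjEq}), $\tilde\mu_{\tau,\nu}$ is a polynomial over $K$ in $t$, two sines and
the four numbers $\Psi_i(\tau(\theta))$. Lemma~\ref{sharpLem} therefore applies to
polynomials in $t$ and $\tilde\mu_{\tau,\nu}$.

Let $\Log$ be the Taylor polynomial of degree $5E$ of $\log$ at $1$. We define the
oscillatory polynomials
\begin{align*}
\ell_{\tau,\nu}&=(\Log\tilde\mu_{\tau,\nu})^\sharp-\sum_{i=0}^n(-2)^{n-i}\Log\mu_{\tau,\nu,i},\\
\xi_\tau&=\frac{V_\tau\,(\ell_{\tau,+}-\ell_{\tau,-})}{2\sqrt{10}},\\
\hat a_j&=\sum_\tau\tau(\theta_j^*)\,\xi_\tau\qquad(0\leq j<m).
\end{align*}

Since $m>n$, we may suppose that the unknowns of $\mathcal S$ are among
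$a_1,\ldots,a_{m-1}$. After homogenising, $\mathcal S$ reads $a_0=1$ and
$Q_k(a_0,\ldots,a_{m-1})=0$ for all $k$, where the $Q_k$ are integral quadratic forms.
The \emph{tests} are the following functions, for all values of the indices:
\begin{itemize}
\item[(T1)] $tg^{4E}-2$ and $T_0\,g^{4E}$;
\item[(T2)] $t\sin^E(\omega_lt)$;
\item[(T3)] $t(\mu-1)^E$ for each product $\mu$ in (\ref{muEq}), and
$\bigl(t(\tilde\mu_{\tau,\nu}-1)^E\bigr)^\sharp$;
\item[(T4)] $g\,\xi_\tau$;
\item[(T5)] $\hat a_0-10$ and $Q_k(\hat a_0,\ldots,\hat a_{m-1})$.
\end{itemize}
Each test is built from outputs of Lemma~\ref{sharpLem} and from polynomials in $t$
and at most two sines. The building uses a bounded number of rounds of linear
combinations and products of two factors. All the tests can therefore be written as
oscillatory polynomials over $L$ in polynomial time. We say that a test is
\emph{passed} at time $t$ if its value lies in $[-1,1]$.

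\begin{lem}\label{decodeLem}
Suppose that the tests (T1)--(T3) are passed at $t\geq0$. Then $t$ is a lattice time.
Write $a=\det(y(t)/u)=\sum_ja_j\theta^j$, with $a_j\in\Z$. Then
\begin{equation}\label{xiEq}
\xi_\tau(t)=\pi^2\tau(a)\bigl(1+O(t^{-\kappa})\bigr)+O(t^{-2}).
\end{equation}
If moreover $|\tau(a)|\leq t^{\kappa/4}$ for all $\tau$, then
\begin{equation}\label{formEq}
\begin{aligned}
\hat a_0&=\pi^2a_0+O(t^{-\kappa/2}),\\
Q_k(\hat a_0,\ldots,\hat a_{m-1})&=\pi^4Q_k(a_0,\ldots,a_{m-1})+O(t^{-\kappa/2}).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The tests (T1) give $tg^{4E}\geq1\geq T_0g^{4E}$, so $t\geq T_0$. By (T2), $t$ is then
a lattice time. As $u$ is a unit, $z=y(t)/u$ lies in $\OK$, and the $a_j$ are indeed
integers.

By (T3) and Lemma~\ref{sharpLem}, each $\mu$ in (\ref{muEq}) and each
$\tilde\mu_{\tau,\nu}$ is within $2t^{-\kappa}$ of $1$. These numbers are therefore
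positive, and $\Log$ differs from $\log$ on them by $O(t^{-5})$.

Fix $\tau$ and omit it from the subscripts. Since $n$ is even, the products
(\ref{muEq}) telescope to
$$
\prod_{i=0}^n\mu_{\nu,i}^{(-2)^{n-i}}=R_{\nu,n}\,\alpha_\nu^{-2^n}=R_{\nu,n}\,N_\nu(u).
$$
Dividing $\tilde\mu_\nu$ by this expression gives $\pi^2UN_\nu(z)=e^{s_\nu}$, where
$$
s_\nu=\log\tilde\mu_\nu-\sum_{i=0}^n(-2)^{n-i}\log\mu_{\nu,i}.
$$
As $2^n$ is moderate, we have $s_\nu=O(t^{-\kappa})$ and $\ell_\nu=s_\nu+O(t^{-5})$. The
mean value theorem gives $s_+-s_-=(e^{s_+}-e^{s_-})(1+O(t^{-\kappa}))$. Using
$|V|\leq t^3$, we obtain
$$
V(\ell_+-\ell_-)=\pi^2\,UV\,\bigl(N_+(z)-N_-(z)\bigr)\bigl(1+O(t^{-\kappa})\bigr)+O(t^{-2}).
$$
Now (\ref{xiEq}) follows from $UV=1+O(t^{-\kappa})$ and (\ref{detEq}).

Finally, suppose that $|\tau(a)|\leq t^{\kappa/4}$ for all $\tau$. Since
$a_j=\sum_\tau\tau(\theta_j^*)\tau(a)$, we have $a_j\ll t^{\kappa/4}$, and (\ref{xiEq})
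gives $\hat a_j=\pi^2a_j+O(t^{-3\kappa/4})$. The $Q_k$ are quadratic forms with moderate
coefficients, so (\ref{formEq}) follows.
\end{proof}

\begin{lem}\label{soundLem}
If all the tests are passed at some $t\geq0$, then $\mathcal S$ has an integer solution.
\end{lem}

\begin{proof}
We apply Lemma~\ref{decodeLem}. By (T1) we have $|g|\geq t^{-\kappa/4}$, so (T4) gives
$|\xi_\tau|\leq t^{\kappa/4}$. By (\ref{xiEq}) it follows that
$|\tau(a)|\leq t^{\kappa/4}$. Then (T5) and (\ref{formEq}) give $|\pi^2a_0-10|<2$ and
$\pi^4|Q_k(a_0,\ldots,a_{m-1})|<2$. The $a_j$ are integers, so $a_0=1$ and every $Q_k$
vanishes.
\end{proof}

\subsection{Finding a Time that Passes the Tests}

We now suppose that $\mathcal S$ has an integer solution with $a_0=1$ and
$|a_j|\leq2^{2^n}$, and we put $a=\sum_ja_j\theta^j$. For a positive integer $s$, let
$r_s=\sum_{j<m}s^{4j}\theta^j$ and
$$
z^{(s)}=1+s\sqrt2+a\sqrt2\,(s^2+\varphi),\qquad
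\beta_s=r_s(1+s\sqrt2)(s^2+\varphi)=\sum_{l=0}^{d-1}s^le_l .
$$
Then $\det\beta_s=0$. For every $b\in\Z$ we have
\begin{equation}\label{lineEq}
\det(z^{(s)}+b\beta_s)=(1+br_ss^2)(a+br_ss)-(s+as^2+br_ss^3)\,br_s=a .
\end{equation}
So each $s$ gives a line of integers of $K$ that all encode our solution. Set
$$
\eta=u^{-14\kappa},\qquad H=\lceil\eta^{-3}\rceil,\qquad S=d(2H+1)^M,\qquad
\lambda=Z^{-1}u^{9\delta}.
$$
We have $S\leq u^{50\kappa M}$, and hence
\begin{equation}\label{SEq}
S^{d^2}\leq u^{\delta/2}.
\end{equation}
We first show, by an argument of Liouville's type, that on one of these lines the
registers move independently of each other.

\begin{lem}\label{dirLem}
There is an integer $s\in[1,S]$ such that
$\bigl\|u\beta_s\sum_{j=1}^Mh_j\gamma^j\bigr\|\geq\lambda$ for every nonzero
$h\in\Z^M\cap[-H,H]^M$.
\end{lem}

\begin{proof}
By the definition of $S$, it suffices to show that each $h$ violates the inequality
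for fewer than $d$ values of $s\in[1,S]$. Fix $h$ and let $\Gamma=\sum_jh_j\gamma^j$.
This is an algebraic integer that does not lie in $K$. Suppose that
$\|u\beta_s\Gamma\|<\lambda$ for $d$ distinct values of $s$.

The coordinates of these $\beta_s$ in the basis $(e_l)$ form a Vandermonde matrix. Its
determinant $q$ is a nonzero integer. By (\ref{SEq}), $q$ and all the cofactors are
$O(u^{\delta/2})$. By Cramer's rule, each $qe_l$ is an integer combination of these
$\beta_s$ with coefficients $O(u^{\delta/2})$. There are therefore integers $k_l$ with
$$
k_l=q\Gamma u\,e_l+O(u^{\delta/2}\lambda),\qquad 0\leq l<d.
$$
Let $k=\sum_lk_l\omega_l\in K$. By (\ref{dualEq}),
\begin{equation}\label{kEq}
\sigma(k)=[\sigma=\id]\,q\Gamma u+O(Z^{-1}u^{19\delta/2}).
\end{equation}

Consider $\rho=\Delta\,(k/u-q\Gamma)\in L$. It is an algebraic integer, because
$\Delta\omega_l\in\OK$ and $u$ is a unit. It is nonzero, because $\Gamma\notin K$. By
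(\ref{kEq}) and (\ref{uEq}) we have $|\rho|\leq u^{-1}$.

We now bound its other conjugates. Every conjugate of $q\Gamma$ is
$O(u^{\delta/2}H)$, hence $O(u^\delta)$. It follows that $k/u=O(u^\delta)$. For
$\sigma\neq\id$, (\ref{kEq}) and (\ref{uEq}) give $\sigma(k/u)=O(u^{21\delta/2})$. All
conjugates of $\rho$ are thus at most $u^{11\delta}$ in absolute value. The norm of
$\rho$ from $L$ to $\Q$ is then a nonzero integer of absolute value at most
$u^{-1+11\delta D}<1$, a contradiction.
\end{proof}

\begin{lem}\label{complLem}
There is a time $t\in[u,u^2]$ at which the squares of the tests sum to at most $1/4$.
\end{lem}

\begin{proof}
Take $s$ from Lemma~\ref{dirLem} and write $\beta=\beta_s$. We have $\beta\geq1$ and
$\sigma(\beta)\ll S^d$, so $|\sigma(\beta)|\leq u^{\delta/d}$ by (\ref{SEq}). The norm of
$\beta$ is a nonzero integer, and $\sigma(z^{(s)})\ll2^{2^n}S^2$. Hence, for all
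$\sigma$,
$$
u^{-\delta}\leq|\sigma(\beta)|\leq u^\delta,\qquad |\sigma(z^{(s)})|\leq u^\delta .
$$
Let $B=\lceil Zu^{-4\delta}\rceil\geq u^{16\delta}$ and $t_0=\pi B\beta u$. We shall
choose an integer $b$ in the interval $I=[B,B+Zu^{-8\delta}]$, and put
$$
z=z^{(s)}+b\beta,\qquad y=uz,\qquad t=\pi y.
$$

\emph{Estimates valid for every $b\in I$.} The bounds above give
$\sigma(z)=B\sigma(\beta)(1+O(u^{-4\delta}))$ for all $\sigma$. In particular $t$ and
$t_0$ lie in $[u,u^2]$. Since $u^{-2\delta}\leq t^{-\delta}\leq t^{-2\kappa}$, we have
\begin{equation}\label{stableEq}
t=t_0\bigl(1+O(t^{-2\kappa})\bigr),\qquad
\pi^2N_{\tau,\nu}(z)=v_\tau\bigl(1+O(t^{-2\kappa})\bigr),
\end{equation}
where $v_\tau=\pi^2B^2N_{\tau,\nu}(\beta)$. This number does not depend on $\nu$, by
(\ref{detEq}) and $\det\beta=0$. For $\sigma\neq\id$, (\ref{uEq}) gives
$\sigma(y)\ll u^{-2\delta}\leq t^{-2\kappa}$. Therefore
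\begin{equation}\label{nearEq}
\omega_lt=\pi\Tr(\omega_ly)+O(t^{-2\kappa}),\qquad\text{where }\Tr(\omega_ly)\in\Z .
\end{equation}

\emph{Choice of $b$.} To the registers $U_\tau$, $V_\tau$ and $R_{\tau,\nu,i}$ we assign
the respective targets
$$
1/v_\tau,\qquad v_\tau,\qquad \alpha_{\tau,\nu}^{(-2)^i}.
$$
By (\ref{uEq}), $|v_\tau|$ and $\alpha_{\tau,\nu}^{-2^n}=N_{\tau,\nu}(u)$ lie in
$[1/u,u]$. So every target has its absolute value in $[1/t_0,t_0]$. If the register
$t^3\sin^E(2\gamma^jt)$ has target $v$, let $w_j$ be the real $E$-th root of $v/t_0^3$,
which exists because $E$ is odd. Let $w_M=(2/t_0)^{\kappa/4}$. The numbers $w_j$ do not
depend on $b$, and $t_0^{-4\kappa}\leq|w_j|\leq1$.

Now $\sin(2\gamma^jt)=\sin\bigl(2\pi(b\vartheta_j+\gamma^juz^{(s)})\bigr)$, where
$\vartheta_j=u\beta\gamma^j$. The interval $I$ contains at least
$Zu^{-8\delta}=u^\delta/\lambda\geq(2H+1)^M/\lambda$ integers. By Lemmas~\ref{dirLem} and
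\ref{KronLem}, we can choose $b\in I$ such that $|\sin(2\gamma^jt)-w_j|\leq2\pi\eta$ for
all $j$. As $\eta\leq t_0^{-7\kappa}$, this gives
$\sin(2\gamma^jt)=w_j(1+O(t^{-2\kappa}))$. By (\ref{stableEq}), every register is then
equal to its target times $1+O(t^{-2\kappa})$, and $tg^{4E}=2+O(t^{-2\kappa})$.

\emph{The values of the tests.} The first test in (T1) is $O(t^{-2\kappa})$, and the
second lies between $0$ and $3T_0/t$. By (\ref{nearEq}), the tests (T2) are
$O(t^{-1})$, the time $t$ is a lattice time, and $y(t)=y$.

Each product $\mu$ in (\ref{muEq}) equals $1$ on the targets, so it is
$1+O(t^{-2\kappa})$ at time $t$. The target of $R_{\tau,\nu,n}$ is $1/N_{\tau,\nu}(u)$, so
(\ref{stableEq}) also gives
$$
\tilde\mu_{\tau,\nu}=\frac{\pi^2N_{\tau,\nu}(uz)}{v_\tau N_{\tau,\nu}(u)}
\bigl(1+O(t^{-2\kappa})\bigr)=1+O(t^{-2\kappa}).
$$
Hence the tests (T3) are $O(t^{-1})$.

Lemma~\ref{decodeLem} now applies, and by (\ref{lineEq}) the element it decodes is our
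$a$. We have $\tau(a)\ll2^{2^n}\leq t^{\kappa/8}$ and $g\ll t^{-\kappa/4}$. By
(\ref{xiEq}), the tests (T4) are $O(t^{-\kappa/8})$. By (\ref{formEq}), the first test
in (T5) is $\pi^2-10+O(t^{-\kappa/2})$ and the others are $O(t^{-\kappa/2})$. There are
polynomially many tests and $t\geq u$, so their squares sum to at most
$$
(\pi^2-10)^2+(3T_0/u)^2+O(u^{-\kappa/4})<1/4 . \qedhere
$$
\end{proof}

We can now state the main theorem of this section.

\begin{thm}\label{encThm}
Let $G_1=tg^{4E}-2,\ G_2,\ G_3,\ldots$ be the tests, and let
$$
h=4\sum_jG_j^2-3 .
$$
Then $h$ is an oscillatory polynomial over $L$, computable from $\mathcal S$ and $n$ in
time polynomial in $n$. Moreover:
\begin{itemize}
\item[(i)] if $\mathcal S$ has an integer solution with entries at most $2^{2^n}$ in
absolute value, then $h(t)\leq-2$ for some $t$ with $1\leq t\leq2^{2^{2n}}$;
\item[(ii)] if $\mathcal S$ has no integer solution, then $h(t)>1$ for all $t\geq0$.
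\end{itemize}
\end{thm}

\begin{proof}
The tests are computable in polynomial time, hence so is $h$. Part (i) is
Lemma~\ref{complLem}, since $u^2=\varepsilon^{2^{n+1}}\leq2^{2^{2n}}$ for large $n$. If
$h(t)\leq1$ for some $t\geq0$, then every test is passed at $t$. So (ii) follows from
Lemma~\ref{soundLem}.
\end{proof}

\section{NEXP-Hardness of the Continuous Skolem Problem}\label{hardSec}

It remains to realise $h$ by a matrix and to remove the irrational numbers from the
instance.

\begin{proof}[Proof of Theorem~\ref{mainThm}]
Compute $\mathcal S$ and $n$ from $w$ by Theorem~\ref{diophThm}. Increase $n$ until it
meets the requirements of Section~\ref{encSec}, and let $h$ be given by
Theorem~\ref{encThm}. Let $\lambda_j$ be its frequencies, and let $J$ bound the degrees
of its polynomial coefficients. In this proof $\sigma$ ranges over the $D$
automorphisms of $L$.

We begin with the last claim of the theorem. Since $G_1(0)=-2$, we have $h(0)>0$. The
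monic polynomial
$$
\prod_{\sigma}\prod_j\bigl(X^2+\sigma(\lambda_j)^2\bigr)^{J+1}
$$
has rational coefficients and can be computed in polynomial time. Its roots lie on
the imaginary axis, because $L$ is totally real. The corresponding differential
operator annihilates $h$. Hence $h(t)=c^T\exp(At)x(0)$, where $A$ is the companion
matrix, $c=(1,0,\ldots,0)^T$ and $x(0)=(h(0),h'(0),\ldots)^T$ has entries in $L$.
Multiplying $A$ by a positive common denominator only rescales time. This proves the
claim.

We now construct an instance with integer data. For an oscillatory polynomial $G$ over
$L$, let $G^\sigma$ be obtained by applying $\sigma$ to its coefficients and
frequencies. Equivalently, $\sigma$ is applied to its Taylor coefficients at $0$, so
this operation respects sums and products. All the $G_j^\sigma$ are real valued, and
$G_1^\sigma(t)=t\sin^{4E}(2\sigma(\gamma)^Mt)-2$. Therefore
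\begin{equation}\label{smallEq}
h^\sigma(t)\geq4\,G_1^\sigma(t)^2-3\geq1\qquad\text{for }0\leq t\leq1 .
\end{equation}

Compute an integer $C\geq1$ with polynomially many digits such that
$|h^\sigma(t)|\leq Ct^J$ for all $\sigma$ and all $t\geq1$. Take a polynomially bounded
integer $\Lambda\geq J+\log(2DC)$, and put
$$
\rho=\Lambda\,(p')^2\,\bigl(\theta+\gamma+\sqrt2+\sqrt5\bigr).
$$
Each of the four summands exceeds its other conjugates by at least $(p')^{-2}$, and
together they generate $L$. So $\rho-\sigma(\rho)\geq\Lambda$ for $\sigma\neq\id$. Define
$$
f(t)=\sum_\sigma e^{\sigma(\rho)t}\,h^\sigma(t).
$$
By (\ref{smallEq}), $f$ is positive on $[0,1]$. For $t\geq1$ we have
$$
|e^{-\rho t}f(t)-h(t)|\leq DCt^Je^{-\Lambda t}\leq1/2 .
$$
By Theorem~\ref{encThm}, $f$ takes a negative value if $w\in\mathcal L$, and is positive
on $\PR$ otherwise.

The derivatives of $f$ at $0$ are traces of elements of $L$, so they are rational.
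Moreover $f$ is annihilated by the differential operator associated with
$$
\prod_\sigma\prod_j\bigl((X-\sigma(\rho))^2+\sigma(\lambda_j)^2\bigr)^{J+1}\in\Q[X].
$$
The companion matrix gives, in polynomial time, a rational instance with
$c=(1,0,\ldots,0)^T$. Clearing the denominators of $A$ and $x(0)$ rescales $t$ and $f$
by positive factors.

Finally, $f$ is continuous and $f(0)>0$. So $f$ has a zero in $\PR$ if and only if
$w\in\mathcal L$, and it is nonnegative on $\PR$ if and only if $w\notin\mathcal L$.
\end{proof}

\begin{cor}
Neither the \CSP{} nor the nonnegativity problem belongs to
$\mathrm{NP}\cup\mathrm{coNP}$. There is a constant $\epsilon>0$ such that neither can be
decided in deterministic time $O(2^{N^\epsilon})$ on integer instances of length $N$.
\end{cor}

\begin{proof}
If one of the problems were in $\mathrm{NP}\cup\mathrm{coNP}$, then NEXP would be contained
in NP or in coNP. In the second case $\mathrm{NP}\subseteq\mathrm{coNP}$, so these two
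classes coincide. In both cases $\mathrm{NEXP}=\mathrm{NP}$, which contradicts the
nondeterministic time hierarchy theorem \cite{SFM78}. For the second statement, apply
Theorem~\ref{mainThm} to a language in EXP that is not decidable in time $O(2^{2|w|})$.
\end{proof}

It was observed in \cite{BDJB} that the \CSP{} is solvable in polynomial time when $A$
is a Metzler matrix and both $c$ and $x(0)$ are nonnegative. A single negative entry
in $c$ is enough to make it intractable.

\begin{cor}
The \CSP{} is NEXP-hard when $A$ and $x(0)$ have nonnegative integer entries and
$c=(1,-1,0,\ldots,0)^T$. It is also NEXP-hard to decide whether two given states of a
continuous-time Markov chain, with rational rates and a rational initial distribution,
are ever equally likely.
\end{cor}

\begin{proof}
Take the integer instance constructed above, and write $A=A^+-A^-$ and $x(0)=x^+-x^-$
with nonnegative integer parts. Consider the system with matrix and initial point
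$$
A'=\begin{pmatrix}A^+&A^-\\A^-&A^+\end{pmatrix},\qquad
x'(0)=\begin{pmatrix}x^+\\x^-\end{pmatrix}.
$$
The difference of the two halves of its state is $x(t)$. So $f$ is the difference of
two coordinates, and reordering them gives the first claim. For the second, let $r$ be
the largest column sum of $A'$. Replace $A'$ by $A'-rI$, add an absorbing state to make
every column sum zero, and normalise $x'(0)$. This multiplies $f$ by a positive
multiple of $e^{-rt}$.
\end{proof}

The functions of Theorem~\ref{encThm} either stay well above zero or drop well below
it within doubly exponential time. For such functions our lower bound is the exact
complexity.

\begin{thm}\label{gapThm}
The following promise problem is NEXP-complete. We are given an oscillatory polynomial
$h$ and a number $k$ in unary, with the promise that either $h(t)\leq-1$ for some
$t\in[0,2^{2^k}]$, or $h(t)\geq1$ on all of that interval. Decide whether the first
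case holds.
\end{thm}

\begin{proof}
Hardness follows from Theorems~\ref{diophThm} and \ref{encThm}. For membership, note
that $|h'|$ is bounded on the interval by a number with exponentially many digits. In
the first case there is therefore a dyadic rational $t$ in the interval, with
exponentially many digits, such that $h(t)\leq-1/2$. Guess $t$, evaluate $h(t)$ to
within $1/4$ in exponential time, and accept if the result is negative.
\end{proof}

\section{Conclusion}

We have shown that deciding whether a linear flow reaches a hyperplane is provably
intractable. Tangential zeros were identified in \cite{BDJB} as the main obstacle to
a decision procedure, but our lower bound does not rely on them. Each of our instances
either changes sign or has no zero at all. The difficulty comes from the arithmetic
that a linear system can perform over a long period of time.

Decidability remains open, and our method does not reach undecidability. The unit $u$
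is certified by a chain of $n$ squarings, and this limits the size of the solutions
that the system is guaranteed to find. By Theorem~\ref{gapThm}, hardness beyond NEXP
would need instances without a gap, or with a later first sign change.

\begin{open}
Is there a polynomial $P$ such that every oscillatory polynomial of description length
$N$ which takes a negative value on $\PR$ does so before time $2^{2^{P(N)}}$?
\end{open}

Our construction uses the polynomial factors in $t$ in an essential way, through
(\ref{conjEq}) and the tests. Its matrices therefore have nontrivial Jordan blocks.

\begin{open}
Is the \CSP{} NEXP-hard, or at least PSPACE-hard, for diagonalisable matrices?
\end{open}

\begin{thebibliography}{00}

\bibitem{BDJB} P. C. Bell, J.-C. Delvenne, R. M. Jungers, V. D. Blondel,
\emph{The Continuous Skolem-Pisot Problem}, Theoretical Computer Science 411,
3625-3634, 2010. Also arXiv:0809.2189.

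\bibitem{BMS85} A. Bertoni, G. Mauri, N. Sabadini, \emph{Simulations among Classes of
Random Access Machines and Equivalence among Numbers Succinctly Represented}, Annals
of Discrete Mathematics 25, 65-90, 1985.

\bibitem{BP02} V. D. Blondel, N. Portier, \emph{The Presence of a Zero in an Integer
Linear Recurrent Sequence is NP-hard to Decide}, Linear Algebra and its Applications
351-352, 91-98, 2002.

\bibitem{Ca88} J. Canny, \emph{Some Algebraic and Geometric Computations in PSPACE},
Proc. 20th ACM Symposium on Theory of Computing, 460-467, 1988.

\bibitem{Ca57} J. W. S. Cassels, \emph{An Introduction to Diophantine Approximation},
Cambridge University Press, 1957.

\bibitem{COW16} V. Chonev, J. Ouaknine, J. Worrell, \emph{On the Skolem Problem for
Continuous Linear Dynamical Systems}, Proc. 43rd ICALP, Article 100, 2016. Also
arXiv:1506.00695.

\bibitem{COW23} V. Chonev, J. Ouaknine, J. Worrell, \emph{On the Zeros of Exponential
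Polynomials}, Journal of the ACM 70(4), Article 26, 2023.

\bibitem{HAB02} W. Hesse, E. Allender, D. A. M. Barrington, \emph{Uniform
Constant-Depth Threshold Circuits for Division and Iterated Multiplication}, Journal
of Computer and System Sciences 65, 695-716, 2002.

\bibitem{LOW26} F. Luca, J. Ouaknine, J. Worrell, \emph{Conjectural Decidability of
the Skolem Problem}, arXiv:2607.15510, 2026.

\bibitem{MA78} K. Manders, L. Adleman, \emph{NP-Complete Decision Problems for Binary
Quadratics}, Journal of Computer and System Sciences 16, 168-184, 1978.

\bibitem{Me26} A. Meiburg, $\exists\R\subseteq\mathsf{CH}$, arXiv:2610.10514, 2026.

\bibitem{MST84} M. Mignotte, T. N. Shorey, R. Tijdeman, \emph{The Distance between
Terms of an Algebraic Recurrence Sequence}, J. Reine Angew. Math. 349, 63-76, 1984.

\bibitem{OW14} J. Ouaknine, J. Worrell, \emph{Ultimate Positivity is Decidable for
Simple Linear Recurrence Sequences}, Proc. 41st ICALP, LNCS 8573, 330-341, 2014.

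\bibitem{Pa94} C. H. Papadimitriou, \emph{Computational Complexity}, Addison-Wesley,
1994.

\bibitem{Ri68} D. Richardson, \emph{Some Undecidable Problems Involving Elementary
Functions of a Real Variable}, Journal of Symbolic Logic 33, 514-520, 1968.

\bibitem{SFM78} J. Seiferas, M. Fischer, A. Meyer, \emph{Separating Nondeterministic
Time Complexity Classes}, Journal of the ACM 25, 146-167, 1978.

\bibitem{SM73} L. Stockmeyer, A. Meyer, \emph{Word Problems Requiring Exponential
Time}, Proc. 5th ACM Symposium on Theory of Computing, 1-9, 1973.

\bibitem{V85} N. Vereshchagin, \emph{Occurrence of Zero in a Linear Recursive
Sequence}, Mathematical Notes 38, 609-615, 1985.

\bibitem{Wa97} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed.,
Springer, 1997.

\end{thebibliography}
\end{document}
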